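\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{claim}[Theorem]{Claim}

\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hm}{H_{\mathrm m}}
\newcommand{\bHm}{\bar H_{\mathrm m}}
\newcommand{\bHr}{\bar H_{\mathrm r}}
\newcommand{\Tm}{T_{\mathrm m}}
\newcommand{\Tr}{T_{\mathrm r}}

\begin{document}
\title[Counting unlabelled graphs on surfaces]
{Asymptotic counting of unlabelled graphs on orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count asymptotically the unlabelled graphs that embed in a fixed orientable surface of genus $g\geq1$. With $n$ vertices there are $(c_g+o(1))\,n^{5(g-1)/2-1}\gamma^n$ of them, where $c_g>0$ and $\gamma$ does not depend on $g$. Only the exponential order was known. The proof rests on an encoding of mirror-symmetric maps by maps with decorated sinks. It also shows that the limiting probability of being connected is the same for all $g\geq 1$.
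\end{abstract}
\maketitle

\section{Introduction}
Graphs embeddable in a fixed surface have been a central family in enumeration since Tutte's work on planar maps. (Graphs are finite and simple, and $\bS_g$ denotes the orientable surface of genus $g$.) For \emph{labelled} graphs the counting problem is solved: the number of those with $n$ vertices that embed in $\bS_g$ is asymptotic to a constant times
$$n^{5(g-1)/2-1}\,\gamma_\ell^{\,n}\,n!,\qquad \gamma_\ell\approx 27.2269.$$
This is due to Gim\'enez and Noy~\cite{GN} for $g=0$, building on~\cite{BGW}. For $g\geq1$ it is due to Chapuy, Fusy, Gim\'enez, Mohar and Noy~\cite{CFGMN} and to Bender and Gao~\cite{BG}.

The number $u_n^{(g)}$ of \emph{unlabelled} graphs with $n$ vertices that embed in $\bS_g$ is not obtained by dividing by $n!$, because a typical graph has exponentially many automorphisms. Denise, Vasconcellos and Welsh~\cite{DVW} proved that $(u_n^{(0)})^{1/n}$ has a limit $\gamma$, and McDiarmid~\cite{McD} proved that $u_n^{(g)}=\gamma^{n+o(n)}$ for every $g$. By~\cite{GN} and~\cite{BGHPS},
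\begin{equation}\label{eq:gamma}
27<\gamma<31.
\end{equation}
Asymptotic equivalents have been found for some planar subfamilies: outerplanar graphs~\cite{BFKV}, subcritical classes~\cite{DFKKR}, and recently cubic planar graphs~\cite{St}. To our knowledge none has been found for $u_n^{(g)}$ in any genus $g\geq1$; see~\cite{KS} for a discussion of unlabelled problems on surfaces.

In this article we settle the problem for all $g\geq1$. The obstacle is that P\'olya theory requires control of the $3$-connected maps having a symmetry, and above all a mirror symmetry. Almost all maps are asymmetric~\cite{RW}, but this does not suffice here. Small symmetric maps occur a linear number of times in a typical graph, so they shift the singularity and might change its nature. Moreover the vertices on a mirror axis are not paired, and there may be many of them.

Our starting point is the device by which Fusy~\cite{Fu} counted involutive Baxter permutations. He keeps one half of a mirror-symmetric plane bipolar orientation, merges the points of the axis into a single sink, and records the lost information by marking edges and corners at that sink. We apply this to polyhedral maps of any genus, with one sink for each circle of the axis. We obtain:
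\begin{itemize}
\item an asymptotic formula (Theorem~\ref{theo:enum}), valid for each $g\geq 1$:
$$u_n^{(g)}\sim c_g\,n^{5(g-1)/2-1}\,\gamma^n,$$
and a formula of the same shape for connected graphs;
\item limit laws (Theorem~\ref{theo:laws}) for the planar components and the non-planar $3$-connected component of a random unlabelled graph on $\bS_g$, with limits that do not depend on $g$.
\end{itemize}
On the torus the formula is simply $u_n^{(1)}\sim c_1\gamma^n/n$. We do not treat the sphere or non-orientable surfaces. The numerical inequalities in the proof can be checked by hand.

\vspace{.2cm}
\noindent\emph{Outline.} We proceed in four steps:
(i) turn a mirror-symmetric map into a map whose marked faces carry words;
(ii) bound the total weight of these maps through a spanning-tree encoding in the spirit of Mullin~\cite{Mu};
(iii) insert the bounds in Walsh's equations for unlabelled networks~\cite{Wa,GLLW}, and show that the planar pieces attached to a $3$-connected core have critical weights;
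(iv) sum over the cores of genus $g$ with a local limit theorem.
The reduction to cores of large face-width in (iv) follows the labelled case~\cite{CFGMN,BG}, and the role of the stable law of index $3/2$ is that described in~\cite{BFSS}.

\section{Mirror-symmetric maps as decorated maps}\label{sec:mirror}
A \emph{map} is a connected multigraph embedded in a closed surface so that all faces are open discs, considered up to homeomorphism. A map on $\bS_g$ is \emph{rooted} if the surface is oriented and a directed edge is distinguished. For $g\geq1$, the \emph{face-width} of an embedding in $\bS_g$ (cellular or not) is the least number of points in which a non-contractible closed curve meets the graph.

A map on $\bS_g$ is \emph{polyhedral} if its graph is simple and $3$-connected and, when $g\geq1$, its face-width is at least $3$. In a polyhedral map every closed face is a disc, and two closed faces meet in a vertex, in an edge, or not at all~\cite[Section~5.5]{MT}. Automorphisms of maps may reverse the orientation, and we view them as homeomorphisms of finite order.

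A \emph{symmetric map} is a pair $(\fm,\sigma)$, taken up to isomorphism, where $\fm$ is polyhedral and $\sigma$ is an automorphism of order $q\geq2$, such that either $q$ is prime or $\sigma$ is a rotation of the sphere. An edge is \emph{axial} if $\sigma$ fixes its two ends, and \emph{flipped} if $\sigma$ exchanges them. The other edges, and the non-fixed vertices, lie in orbits of size $q$. The \emph{weight} $w(\fm,\sigma)$ is the product of a factor $x$ for each fixed vertex, $t$ for each axial edge, $u$ for each flipped edge, $a_q$ for each other orbit of vertices, and $\delta_q$ for each other orbit of edges. We write $a=a_2$ and $\delta=\delta_2$. In this section and the next, the weights are nonnegative numbers such that
\begin{equation}\label{eq:box}
x\leq0.047,\qquad t,u\leq1.68,\qquad a_q\leq0.0016\cdot27^{2-q},\qquad \delta_q\leq1.007.
\end{equation}

We call $\sigma$ a \emph{mirror} if it fixes infinitely many points. It is then an orientation-reversing involution, and its fixed set, the \emph{axis}, consists of $b\leq g+1$ disjoint circles. The quotient $\bS_g/\sigma$ has Euler characteristic $1-g$ and $b$ boundary circles. One recovers $(\bS_g,\sigma)$ from it by taking the orientation double cover and gluing the two sheets along the boundary.

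\begin{claim}\label{claim:face}
If $\sigma$ is a mirror, a closed face meets the axis in a vertex, in an axial edge, in a single arc across the face, or not at all.
\end{claim}
\begin{proof}
If $\sigma F=F$, then $\sigma$ is a reflection of the disc $F$ and fixes one arc. Otherwise the fixed points of $F$ lie in $F\cap\sigma F$, which is $\sigma$-invariant and is empty, a vertex or an edge. This edge cannot be flipped, because a mirror preserves each face incident to a flipped edge.
\end{proof}

Shrink each boundary circle of the quotient to a point, called a \emph{sink}. This gives a map on a closed surface $\Sigma$ of Euler characteristic $1-g+b$, which we call the \emph{half-map}. Axial edges have disappeared, and each flipped edge has become an edge leading to a sink. No edge has both ends at sinks, since an edge of $\fm$ with two fixed ends is axial. By Claim~\ref{claim:face}, each face of the half-map has at most one corner at a sink. Such a corner is called \emph{plain}, \emph{solid} or \emph{open} according as the face met the axis in a vertex, an axial edge or an arc.

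Choose a direction of travel around each sink, and give each sink-edge a letter. The letter is $\mathsf c$ if the edge comes from a flipped edge, in which case the preceding sink-corner is open. Otherwise the letter is $\mathsf p$, $\mathsf s$ or $\mathsf o$ according as the preceding sink-corner is plain, solid or open.

A fixed vertex has degree at least $3$, so it is incident to a non-axial edge. The letters around a sink therefore describe everything that the corresponding circle meets. Hence the lettered half-map determines $(\fm,\sigma)$, and the parameters are transferred as follows:
\begin{center}
\begin{tabular}{rcl}
fixed vertices & $\leftrightarrow$ & letters $\mathsf s$ and $\mathsf o$,\\
axial edges & $\leftrightarrow$ & letters $\mathsf s$,\\
flipped edges & $\leftrightarrow$ & letters $\mathsf c$,\\
other orbits of vertices & $\leftrightarrow$ & non-sink vertices,\\
other orbits of edges & $\leftrightarrow$ & edges not lettered $\mathsf c$.
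\end{tabular}
\end{center}
Accordingly we give $\mathsf c,\mathsf p,\mathsf s,\mathsf o$ the weights $u,\ \delta,\ xt\delta,\ x\delta$.

Now delete the sinks and their edges. The faces around a sink are distinct and touch no other sink, so they merge into an open disc. We are left with a map $\fn$ on $\Sigma$ having $b$ distinct \emph{marked faces}. Its other faces are copies of faces of $\fm$, so they have degree at least $3$. Each corner of a marked face carries a word, possibly empty, formed by the letters of the edges deleted there. (If $\fn$ has no edge, then $g=0$ and there is a single cyclic word.)

\begin{claim}\label{claim:word}
In the word of a corner, $\mathsf c$ occurs at most once and $\mathsf p$ never follows another letter.
\end{claim}
\begin{proof}
Two letters $\mathsf c$ would give two edges of $\fm$ between a vertex and its image. A letter $\mathsf p$ following another letter would give a face of degree $2$ in $\fm$.
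\end{proof}

Put $\beta=x(1+t)\delta$, so that $\beta<0.127$ by~\eqref{eq:box}. The words in $\mathsf s,\mathsf o$ have total weight $\Lambda_0=1/(1-\beta)$. Allowing one letter $\mathsf c$ gives $\Lambda_1=\Lambda_0+u\Lambda_0^2$. Allowing also an initial $\mathsf p$ gives $(1+\delta)\Lambda_1$. We have
\begin{equation}\label{eq:words}
\Lambda_0<1.15,\qquad \Lambda_1<3.4,\qquad (1+\delta)\Lambda_1<7.
\end{equation}
So the whole axis costs a factor of at most $7$ per corner of a marked face.

\section{Encoding by trees and dissections}\label{sec:trees}
Fix a closed surface $\Sigma$, orientable or not, and an integer $b\geq1$. Let $\mathcal N(\Sigma,b)$ be the class of maps on $\Sigma$ with $b$ distinct marked faces, such that all unmarked faces have degree at least $3$. Each marked face is \emph{rooted}, meaning that a corner and a direction of travel are chosen in it. For such a map, let $k$ be the number of vertices, $e$ the number of edges, and $\ell$ the total degree of the marked faces.

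\begin{Lemma}\label{lem:maps}
For every constant $c$, the sum of $(e+1)^c\,a^k\delta^e7^\ell$ over $\mathcal N(\Sigma,b)$ is finite. For the sphere with one marked face,
$$\Theta:=\sum_{\mathcal N(\bS_0,1)}a^{k-1}\delta^e7^\ell\leq1.16.$$
\end{Lemma}
\begin{proof}
We may take $a=0.0016$ and $\delta=1.007$. Given $\fn\in\mathcal N(\Sigma,b)$, choose a spanning forest of the dual map in which each tree contains exactly one marked face, and delete the corresponding edges of $\fn$. This leaves a map $\fn_0$ on $\Sigma$ with $b$ rooted faces, $k$ vertices and $e_0=k+b-\chi(\Sigma)$ edges.

The deleted edges dissect each face of $\fn_0$. Starting from the root, the dissection is a sequence of \emph{pieces}, one for each side of the marked face of $\fn$. A piece is either a side of an edge of $\fn_0$, or a deleted edge followed by an unmarked face whose other sides, at least two in number, again carry pieces. In particular $e\leq3e_0$. With weight $s$ per side of $\fn_0$ and $\delta$ per deleted edge, the series $\Delta(s)$ of pieces satisfies
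$$\Delta=s+\frac{\delta\Delta^2}{1-\Delta}.$$
For $s_0=\frac17-\frac{\delta}{42}$ the number $\frac17$ solves this equation, so $7\Delta(s_0)\leq1$. By induction on $L$ it follows that $[s^L]\,(1-7\Delta(s))^{-1}\leq s_0^{-L}$.

The face degrees of $\fn_0$ add up to $2e_0$. Hence the maps $\fn$ lying over a given $\fn_0$ have total weight at most $a^k(\delta/s_0^2)^{e_0}$, and $a\delta/s_0^2<0.115$. The map $\fn_0$ is obtained from a plane tree by adding a bounded number of edges, possibly twisted, and placing the roots. So there are at most $4^k(k+1)^{O(1)}$ choices for it. As $4\cdot0.115<1$, the sum converges.

For the sphere and $b=1$, the map $\fn_0$ is a rooted plane tree with $k-1$ edges. The Catalan series then gives $\Theta\leq(1-\sqrt{0.54})/0.23<1.16$.
\end{proof}

\begin{Proposition}\label{prop:sym}
For each $g\geq0$, under~\eqref{eq:box}, the sum of $w(\fm,\sigma)$ over all symmetric maps on $\bS_g$ is finite.
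\end{Proposition}
\begin{proof}
For mirrors, finitely many pairs $(\Sigma,b)$ occur, and~\eqref{eq:words} and Lemma~\ref{lem:maps} give the result.

Suppose that $\sigma$ is not a mirror. By the Riemann--Hurwitz formula it has at most $2g+2$ fixed points, and finitely many closed surfaces occur as the quotient. There is no axial edge, and the fixed vertices and flipped edges are bounded in number. Take the quotient of $\fm$ and delete the pendant half-edges that come from flipped edges. Mark the faces that contain the image of a fixed point (or an arbitrary face if there is none), and root them. The unmarked faces have degree at least $3$, so we get an element of some $\mathcal N(\Sigma,b)$ with $b$ bounded.

To recover $(\fm,\sigma)$ we must specify the branch points, in $(e+1)^{O(1)}$ ways. We must also specify a homomorphism from the fundamental group of the punctured quotient to $\mathbb Z/q\mathbb Z$, in $q^{O(1)}$ ways. There is at least one orbit of non-fixed vertices, so by~\eqref{eq:box} and Lemma~\ref{lem:maps} the contribution of order $q$ is $O(q^{O(1)}27^{-q})$. This is summable.
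\end{proof}

On the sphere we need explicit bounds. We define five series in the weights:
\begin{itemize}
\item $\Hm$ is half the total weight of the rooted $3$-connected planar maps having a mirror for which the root edge is axial.
\item $\bHm$ and $\bHr$ are defined likewise, with the root edge flipped by a mirror and by a half-turn respectively.
\item $\Tm$ is the sum, over the $3$-connected planar graphs $K$ with a root vertex $v$, of $|\Aut(K,v)|^{-1}\sum_\sigma w(K,\sigma)$, where $\sigma$ ranges over the mirrors fixing $v$.
\item $\Tr$ is the same sum over the non-trivial rotations fixing $v$.
\end{itemize}
In the first three series the root edge and its ends are not weighted, and in the last two $v$ is not weighted. A rotation has two fixed points, one of which is at the root. So $\bHr$ and $\Tr$ are affine in $(x,u)$ and free of $t$, and they converge under~\eqref{eq:box} by Proposition~\ref{prop:sym}.

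\begin{Lemma}\label{lem:planar}
Under~\eqref{eq:box}, and if $x\geq0.0354$, we have
$$\Hm\leq0.092,\qquad \bHm\leq0.167,\qquad \Tm\leq0.018.$$
\end{Lemma}
\begin{proof}
Let $W$ be the total weight of the planar half-maps with a direction and a distinguished sink-edge, the letter of that edge not being weighted. Root $\fn$ at the corner containing this edge. The letters that follow it in this corner contribute at most $\Lambda_1$, by Claim~\ref{claim:word}. Those that precede it contribute at most $7$, as does each other corner. If $\fn$ has no edge, there is only the factor $\Lambda_1$. Hence $W\leq\Lambda_1a\Theta<0.0064$.

For $\Hm$, keep the half on the left of the root edge, and distinguish the first sink-edge after the root edge. It has letter $\mathsf s$. Removing the weight $x^2t$ of the root edge and its ends gives $\Hm\leq\delta W/(2x)\leq0.092$.

For $\Tm$, we may bound the sum by the total weight of the isomorphism classes of triples $(K,v,\sigma)$. Distinguish the first sink-edge at $v$, which has letter $\mathsf s$ or $\mathsf o$. This gives $\Tm\leq(1+t)\delta W\leq0.018$.

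For $\bHm$, keep the half containing the origin of the root edge, and distinguish the root edge, which has letter $\mathsf c$. The root vertex of $\fn$ is now unweighted, and $\Lambda_1$ can be replaced by $\Lambda_0$. The half-map reduced to a single edge does not occur. Hence $\bHm\leq(\Lambda_0\Theta-1)/2\leq0.167$.
\end{proof}

\section{Planar pieces}\label{sec:pieces}
A \emph{network} is a graph with at least one edge and two ordered \emph{poles}, which is $2$-connected and planar once the edge between the poles is added (if absent). Here $K_2$ counts as $2$-connected. A network is \emph{dressed} by attaching a vertex-rooted connected planar graph at each non-pole vertex, and its size is then its number of non-pole vertices.

Let $f(z)=\sum f_nz^n$ count unlabelled vertex-rooted connected planar graphs. Its radius of convergence is $\rho:=1/\gamma$. Let $d(z)=\sum d_nz^n=1+2z+\cdots$ count unlabelled dressed networks, and let $\bar d(z)$ count those having an automorphism that exchanges the poles. We have $d_n\leq2(n+2)f_{n+2}$, so $d$ and $\bar d$ converge for $|z|<\rho$. The aim of this section is to show that $(f(\rho),d(\rho))$ is a singular point of the series of $3$-connected planar maps.

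That series, with $x$ marking vertices and $t$ marking edges, was found by Mullin and Schellenberg~\cite{MS}:
$$M(x,t)=x^2t^2\Big(\frac1{1+xt}+\frac1{1+t}-1-Q\Big),\qquad Q=\frac{(1+U)^2(1+V)^2}{(1+U+V)^3},$$
where $U=xt(1+V)^2$ and $V=t(1+U)^2$. For $t>0$ its radius of convergence in $x$ is the decreasing function $\xi(t)$ parametrized by
\begin{equation}\label{eq:curve}
\xi=\frac{r^3(2+r)}{1+2r},\qquad t=\eta(r):=\frac3{4r(2+r)},\qquad r>0.
\end{equation}
Near each point of this curve, $M=M_1+M_2\,\theta^{3/2}$, where $\theta=\xi(t)-x$ and $M_1,M_2$ are analytic with $M_2\neq0$; see~\cite{BGW} and~\cite[Chapter~9]{Dr}. Put
$$S=\frac{xt^2}{1+xt},\qquad H_0=\frac{M}{2x^2t},\qquad T_0=\frac{\partial}{\partial x}\int_0^t\frac{M(x,s)}{4s}\,ds.$$
The series $T_0$ counts labelled $3$-connected planar graphs with an unlabelled root vertex. Integrating and differentiating the local form of $M$, we see that $T_0$ is also of the form $(\text{analytic})+(\text{analytic})\,\theta^{3/2}$.

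Differentiating the equations for $U$ and $V$ gives
$$x\,\partial_xQ=-\frac{QU}{1+U+V},\qquad t\,\partial_tQ=-\frac{Q(U+V)}{1+U+V},$$
and therefore
\begin{align*}
\partial_t(S+H_0)&=\frac12\Big(1-\frac1{(1+xt)^2}+\frac1{(1+t)^2}-\frac{Q}{1+U+V}\Big),\\
x\,\partial_x(S+H_0)&=\frac t2\Big(\frac{xt}{(1+xt)^2}+\frac{QU}{1+U+V}\Big).
\end{align*}
For $t\geq1$ we have $Q\leq\frac12$ (because $M\geq0$) and $V\geq1+2U$. Thus, for $t\geq1$ and $x\leq\xi(t)$,
\begin{equation}\label{eq:der}
\partial_t(S+H_0)\leq xt+\tfrac18,\qquad x\,\partial_x(S+H_0)\leq xt^2+\tfrac t{12}.
\end{equation}

As is customary in the unlabelled setting~\cite{DFKKR}, we give fixed points their own variable. Weight a permutation of the non-root vertices of a graph by $x$ per fixed point and by $f(z^q)$ per cycle of length $q\geq2$. Let $D(x,z)$ be the sum, over unlabelled networks, of the average weight of a pole-fixing automorphism. Let $\bar D(x,z)$ be the analogous sum for pole-exchanging automorphisms. Let $B(x,z)$ be the analogous sum for vertex-rooted $2$-connected planar graphs. These series have nonnegative coefficients, and P\'olya's theorem gives $d=D(f,z)$ and $\bar d=\bar D(f,z)$.

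From now on we set $a_q=f(z^q)$ and $\delta_q=d(z^q)$, so that the five series of Section~\ref{sec:trees} become series in $(x,t,u,z)$. The decomposition into blocks, and the decomposition of networks into parallel, series and polyhedral ones~\cite{Wa,GLLW}, give
\begin{equation}\label{eq:system}
f=z\,e^{B(f,z)+A(z)},\qquad D=\Phi(x,D,\bar D,z),\qquad \bar D=\bar\Phi(x,D,\bar D,z),
\end{equation}
where
$$1+\Phi=2e^{S+H_0+\Hm+E(z)},\qquad 1+\bar\Phi=2e^{\bar S+\bHm+\bHr+\bar E(z)},\qquad \bar S=\frac{\delta(x+au)}{1+a\delta}.$$
Here the factor $2$ records whether the poles are adjacent, and $S,\bar S$ count series networks. The polyhedral terms come from Whitney's theorem: an automorphism of a $3$-connected planar graph that preserves the root edge is the identity, a mirror or a half-turn. The series $A,E,\bar E$ account for cycles of length at least $2$ among the blocks at the root or the parallel components. They have nonnegative coefficients and radius of convergence at least $\sqrt\rho$.

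We write $F\preceq G$ for coefficientwise inequality.

\begin{claim}\label{claim:B}
We have $B(x,z)=\mathcal B(x,D,\bar D,z)$, where $\mathcal B-T_0-\Tm-\Tr$ is analytic for $x,t,u>0$ and $0<z<\sqrt\rho$. Moreover, with $\Tm,\Tr$ evaluated at $(x,D,\bar D,z)$,
\begin{equation}\label{eq:dom}
\Tr\preceq B\preceq xD+\tfrac12a\delta\,(x\delta+\bar D)+\Tm+\Tr.
\end{equation}
\end{claim}
\begin{proof}
The graph $K_2$ contributes $x$. Any other $2$-connected graph has a decomposition tree~\cite[Section~2]{GLLW}, whose white nodes are polygons and $3$-connected components, and whose black nodes are separating pairs. The nodes containing the root vertex $v$ form a subtree. An automorphism $\sigma$ fixing $v$ preserves colours, so it fixes a non-empty subtree of that subtree. Hence $B-x$ is the sum of the contributions with a marked fixed node, minus the contribution with a marked fixed tree edge.

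The $3$-connected nodes contribute $T_0+\Tm+\Tr$. Put $L=\log\frac{1+D}2-E$ and $s_2=S(a,\delta)$. By the expressions for the three rootings in~\cite[Section~3]{GLLW}, the polygons, the black nodes and the tree edges contribute respectively
\begin{gather*}
\frac{x^2D^3}{2(1+xD)^2}+\frac{a\delta}2\big(x(\delta-s_2)+\bar D-\bar S\big),\\
x\Big(D-1-2L-\frac{S^2+s_2}2\Big),\qquad x\big(L(D-1)-S^2\big).
\end{gather*}
This proves the first assertion.

For the upper bound in~\eqref{eq:dom}, pick a fixed node containing $v$. If it is black, or if $\sigma$ acts trivially on it, then the graph is a network whose poles are $v$ and another fixed vertex. These cases and $K_2$ are dominated by $xD$. Otherwise the node is a reflected polygon, or a $3$-connected component on which $\sigma$ is a mirror or a rotation. This gives the other terms.

For the lower bound, a rotation about $v$ fixes no edge at $v$. The rotated node is then the only fixed node containing $v$, so $\Tr$ counts each pair (graph, $\sigma$) at most once.
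\end{proof}

\begin{claim}\label{claim:box}
The values $x_*=f(\rho)$, $t_*=d(\rho)$, $u_*=\bar d(\rho)$ are finite, and
$$x_*\leq\xi(t_*),\qquad \tfrac1{31}<x_*<0.0425,\qquad 1\leq u_*\leq t_*<1.18.$$
Moreover $f(\rho^2)<0.0016$ and $d(\rho^2)<1.007$.
\end{claim}
\begin{proof}
For $0<z<\rho$ the value $H_0(f(z),d(z))$ is finite by~\eqref{eq:system}, so $f(z)\leq\xi(d(z))$. As $f(z)\geq z$ and $d(z)\geq1$, both series stay bounded, and $x_*\leq\xi(t_*)$. By~\eqref{eq:gamma} we have $x_*>1/31$ and $t_*\geq1+2\rho>1.06$.

The curve~\eqref{eq:curve} passes through $(0.0320\ldots,\,1.174\ldots)$ at $r=0.28$ and through $(0.04247\ldots,\,1.047\ldots)$ at $r=0.31$. Hence $t_*<1.18$ and $x_*<0.0425$. Finally, $f(\rho^2)\leq\rho x_*$ and $d(\rho^2)-1\leq\rho(t_*-1)$, with $\rho<1/27$.
\end{proof}

Put $P=(x_*,t_*,u_*)$ and $\mathbf v=(x_*/10,\ 1/2,\ 1/2)$. Since $f(z^q)\leq z^{q-2}f(z^2)$, Claim~\ref{claim:box} shows that~\eqref{eq:box} holds at $P+\mathbf v$ for all real $z$ close to $\rho$, on either side. Hence, near $(P,\rho)$, every ingredient of $\mathcal B,\Phi,\bar\Phi$ is analytic, except possibly $H_0$ and $T_0$. These two have continuous first derivatives up to the curve~\eqref{eq:curve}.

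\begin{Lemma}\label{lem:jac}
At $(P,\rho)$ the matrix $J=\partial(\Phi,\bar\Phi)/\partial(t,u)$ is nonnegative, with row sums less than $1$. Moreover $x_*\,\partial_xB(x_*,\rho)\leq0.8$. Consequently the system
\begin{equation}\label{eq:three}
x=z\,e^{\mathcal B+A},\qquad t=\Phi,\qquad u=\bar\Phi
\end{equation}
has an invertible Jacobian with respect to $(x,t,u)$ at $(P,\rho)$.
\end{Lemma}
\begin{proof}
Write $\nabla$ for the derivative along $\mathbf v$ at $(P,\rho)$. A series $F$ with nonnegative coefficients satisfies $\nabla F\leq F(P+\mathbf v)$. If it is also affine in $(x,u)$ and free of $t$, then $\nabla F\leq F(P)/2$.

By~\eqref{eq:der} and Claim~\ref{claim:box} we have $\nabla(S+H_0)<0.104$ and $\nabla\bar S<0.006$. By~\eqref{eq:system} we have $\bHr(P)\leq\log\frac{1+u_*}2<0.087$. Lemma~\ref{lem:planar}, applied at $P+\mathbf v$, now gives
\begin{align*}
\nabla\Phi&\leq2.18\,(0.104+0.092)<\tfrac12,\\
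\nabla\bar\Phi&\leq2.18\,(0.006+0.167+0.044)<\tfrac12.
\end{align*}
The partial derivatives of $\Phi$ and $\bar\Phi$ in $x,t,u$ are nonnegative, so the assertion on $J$ follows.

By continuity these two inequalities persist at $(f(z),d(z),\bar d(z),z)$ for $z<\rho$ close to $\rho$. There $D$ and $\bar D$ are analytic in $x$. Differentiating~\eqref{eq:system} in $x$, we deduce that $\frac{x_*}{10}\partial_xD$ and $\frac{x_*}{10}\partial_x\bar D$ are at most $\frac12$. These bounds pass to the limit $z=\rho$.

Next, $B(f(z),z)$ counts rooted connected planar graphs whose root lies in exactly one block, the root being unweighted. Choosing a neighbour of the root turns such a graph into a dressed network with a rooted graph attached at one pole. Hence $\Tr(P)\leq B(x_*,\rho)\leq x_*t_*$. Differentiating the upper bound in~\eqref{eq:dom} gives
$$\frac{x_*}{10}\,\partial_xB(x_*,\rho)\leq\Big(\frac{x_*t_*}{10}+\frac{x_*}2\Big)+0.001+0.018+\frac{x_*t_*}2<0.08.$$

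Finally, eliminating $t$ and $u$ shows that for $z<\rho$ the Jacobian determinant of~\eqref{eq:three} along the solution is $\det(I-J)\,\big(1-f\,\partial_xB(f,z)\big)$. This has a positive limit as $z\to\rho$.
\end{proof}

\begin{Proposition}\label{prop:crit}
We have $x_*=\xi(t_*)$. There are constants $c_f\geq0$ and $c_d>0$ such that
$$f_n\rho^n=(c_f+o(1))\,n^{-5/2},\qquad d_n\rho^n=(c_d+o(1))\,n^{-5/2}.$$
\end{Proposition}
\begin{proof}
If $x_*<\xi(t_*)$, the system~\eqref{eq:three} is analytic at $(P,\rho)$. By Lemma~\ref{lem:jac} and the implicit function theorem, $f$ is then analytic at $\rho$, contradicting Pringsheim's theorem. So $x_*=\xi(t_*)$.

Lemma~\ref{lem:jac} also shows that $f',d',\bar d'$ have finite limits at $\rho$. Replace the unknown $x$ by $\theta=\xi(t)-x$. The Jacobian of~\eqref{eq:three} in $(\theta,t,u,z)$ has rank $3$. Its kernel is spanned by $(\theta',d'(\rho),\bar d'(\rho),1)$, where $\theta'=\xi'(t_*)d'(\rho)-f'(\rho)<0$. So the Jacobian in $(t,u,z)$ is invertible.

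With $\theta=\zeta^2$ the system becomes analytic, and has no term linear in $\zeta$. Hence $t,u,z$ are analytic functions of $\zeta$ without linear term, and $z=\rho+\zeta^2/\theta'+O(\zeta^3)$. Inverting the last relation, we find that $f$ and $d$ are convergent power series in $Z=\sqrt{1-z/\rho}$ without linear term. The coefficient of $Z^3$ in $d$ is not zero. Indeed $H_0(f,d)\preceq d$, and $\partial_x^2H_0$ is infinite on the curve~\eqref{eq:curve}, so $d''(\rho)=\infty$.

It remains to exclude other singularities on the circle $|z|=\rho$. Let $x<x_*$ be close to $x_*$. The equations for $D,\bar D$ are analytic at the corresponding point with $z=\rho$, and $I-J$ is invertible there. So $D$, $\bar D$ and $B$ are analytic at $(x,\rho)$. By Pringsheim's theorem they converge at $((1+\epsilon)x,(1+\epsilon)\rho)$ for some $\epsilon>0$.

Now let $|z_0|=\rho$ with $z_0\neq\rho$. Since $f_1,f_2>0$, we have $|f(z_0)|<x_*$. Thus $B$ and $D$ are analytic at $(f(z_0),z_0)$, and $|f\,\partial_xB|\leq0.8$ there. By the first equation of~\eqref{eq:system}, $f$ is analytic at $z_0$, and then so is $d=D(f,z)$. The transfer theorem~\cite[Chapter~VI]{FS} gives the two estimates.
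\end{proof}

\section{Counting}\label{sec:count}
Fix $g\geq1$, and put $\alpha=5(g-1)/2-1$, so that $\alpha\geq-1$. Call a graph \emph{wide} if it has an embedding in $\bS_g$ of face-width at least $2g+3$. Call it \emph{narrow} if it embeds in $\bS_g$ but is not wide. A \emph{core} is a wide $3$-connected graph. We rely on two known results.

\begin{Lemma}[Robertson and Vitray~\cite{RV}; see also~\cite{MT,CFGMN}]\label{lem:RV}
A wide graph has exactly one non-planar connected component, one non-planar block and one non-planar $3$-connected component, and the last is a core. A core has genus $g$, and its embedding in $\bS_g$ is unique up to homeomorphism.
\end{Lemma}

\begin{Lemma}[Bender and Gao~\cite{BG}]\label{lem:BG}
Let $M_g(k,m)$ be the number of rooted $3$-connected maps on $\bS_g$ with $k$ vertices, $m$ edges and face-width at least $2g+3$. Put $\nu=m/k$ and $r=(3-\nu)/(2\nu-3)$. As $k\to\infty$, uniformly for $\nu$ in a compact subset of $(3/2,3)$,
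$$M_g(k,m)\sim C_g(r)\,k^{5g/2-3}\Big(\frac{r^3(2+r)}{1+2r}\Big)^{-k}\eta(r)^{-m},$$
where $C_g$ is an explicit positive continuous function.
\end{Lemma}
\noindent(This combines their estimate for all $3$-connected maps with their theorem that almost all of these maps have large face-width.)

We also use an elementary bound. Suppose that $j$ independent nonnegative integer random variables each take the value $n\geq1$ with probability at most $Cn^{-5/2}$. If they add up to $n$, one of them is at least $n/j$. Hence
\begin{equation}\label{eq:jump}
\bP(\text{their sum equals }n)\leq C\,j^{7/2}\,n^{-5/2}.
\end{equation}

By Lemma~\ref{lem:RV}, a connected wide graph is obtained from a unique core $K$ by attaching a rooted connected planar graph at each vertex and replacing each edge by a dressed network. Conversely, every graph obtained in this way is wide. So the unlabelled connected wide graphs with core $K$ are the orbits of $\Aut(K)$ on such assignments. We call a graph \emph{rigid} if its orbit is free, that is, if all its automorphisms fix the core pointwise.

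\begin{claim}\label{claim:rigid}
The number of non-rigid connected wide graphs with $n$ vertices is $O(n^{-5/2}\gamma^n)$.
\end{claim}
\begin{proof}
A non-rigid assignment is fixed by some $\sigma\in\Aut(K)$ of prime order $q$. By uniqueness of the embedding, $(K,\sigma)$ is a symmetric map. The assignments fixed by $\sigma$ are counted by the series $w(K,\sigma)$ evaluated at $(x,t,u)=(f(z),d(z),\bar d(z))$. Let $w_*(K,\sigma)$ be the value of this series at $z=\rho$.

If $K$ has $k$ vertices, this series is a product of $O(k)$ factors $f(z)$, $d(z)$, $\bar d(z)$, $f(z^q)$, $d(z^q)$, with $q\leq k$. Normalize each factor at $z=\rho$ to a probability generating function. By Proposition~\ref{prop:crit}, it gives the value $n$ probability $O(k^{5/2}n^{-5/2})$. By~\eqref{eq:jump}, the coefficient of $z^n$ in the product is $O\big(k^6\,w_*(K,\sigma)\,n^{-5/2}\gamma^n\big)$.

Now apply Proposition~\ref{prop:sym} at the point $P+\mathbf v$, with $z$ slightly larger than $\rho$. The weight of $(K,\sigma)$ there is at least $(1+\epsilon)^kw_*(K,\sigma)$ for some $\epsilon>0$. Hence $\sum k^6w_*(K,\sigma)$ is finite.
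\end{proof}

A core with $m$ edges yields $4m/|\Aut(K)|$ rooted maps. So, up to an error bounded by Claim~\ref{claim:rigid}, the connected wide graphs with $n$ vertices are counted by
\begin{equation}\label{eq:main}
[z^n]\sum_{k,m}\frac{M_g(k,m)}{4m}\,f(z)^kd(z)^m=\gamma^n\sum_{k\leq n}\sum_m\omega_{k,m}\,\bP(S_{k,m}=n).
\end{equation}
Here $\omega_{k,m}=M_g(k,m)\,x_*^kt_*^m/(4m)$. The variable $S_{k,m}$ is a sum of $k$ copies of $X$ and $m$ copies of $Y$, all independent, where
$$\bP(X=n)=f_n\rho^n/x_*,\qquad \bP(Y=n)=d_n\rho^n/t_*.$$
By Proposition~\ref{prop:crit}, the point $(x_*,t_*)$ lies on the curve~\eqref{eq:curve}. Let $r_*$ be its parameter, and put
$$\mu=\frac{3(1+r_*)}{1+2r_*},\qquad \lambda=\bE X+\mu\,\bE Y.$$
These constants are finite and do not depend on $g$. Call $m$ \emph{typical} for $k$ if $|m-\mu k|\leq k^{3/5}$.

\begin{claim}\label{claim:weights}
There are constants $\kappa_g>0$ and $c>0$ such that the sum of $\omega_{k,m}$ over typical $m$ is asymptotic to $\kappa_gk^\alpha$, and the sum over the other $m$ is $O(\exp(-ck^{1/5}))$.\end{claim}
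\begin{proof}
In the range of Lemma~\ref{lem:BG} we have
$$\omega_{k,m}\sim\frac{C_g(r)}{4\nu}\,k^{5g/2-4}e^{-kI(\nu)},\qquad I(\nu)=\log\frac{\xi(\eta(r))}{x_*}+\nu\log\frac{\eta(r)}{t_*}.$$
From~\eqref{eq:curve} one checks that $d\log\xi=-\nu\,d\log\eta$ along the curve. Hence $I'(\nu)=\log(\eta(r)/t_*)$ and $I''>0$, while $I(\mu)=I'(\mu)=0$. Laplace's method gives the claim for $\nu$ in a fixed neighbourhood of $\mu$, with
$$\kappa_g=\frac{C_g(r_*)}{4\mu}\sqrt{\frac{2\pi}{I''(\mu)}}.$$

For the remaining values we have $3k/2\leq m\leq3k+6g$. Insert a wheel with $j=\lceil\epsilon k\rceil$ spokes in the face to the left of the root edge. Join three consecutive vertices of its rim to the first three vertices of that face. This preserves $3$-connectivity, does not decrease the face-width, and can be undone. So $M_g(k,m)\leq M_g(k+j+1,m+2j+3)$.

For fixed $\epsilon$, the new ratio of edges to vertices lies in a compact subset of $(3/2,3)$. For small $\epsilon$ it stays away from $\mu$, so that $I\geq I_0>0$ there, with $I_0$ independent of $\epsilon$. Hence $\omega_{k,m}\leq k^{O(1)}e^{-I_0k}(x_*t_*^2)^{-j}$, which is exponentially small if $\epsilon$ is small enough.
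\end{proof}

\begin{Lemma}\label{lem:renewal}
The double sum on the right of~\eqref{eq:main} is asymptotic to $\kappa_g\lambda^{-\alpha-1}n^\alpha$. The terms with $m$ not typical or with $|k-n/\lambda|>Rn^{2/3}$ contribute $O(R^{-1/2}n^\alpha)+o(n^\alpha)$, for every large constant $R$.
\end{Lemma}
\begin{proof}
By~\eqref{eq:jump} and Claim~\ref{claim:weights}, the non-typical $m$ contribute $O(n^{-5/2})$. From now on $m$ is typical, so that $\bE S_{k,m}=\lambda k+O(k^{3/5})$.

The variable $Y$ takes the values $0$ and $1$ with positive probability. As $c_d>0$, it lies in the normal domain of attraction of a stable law of index $3/2$. Gnedenko's local limit theorem~\cite[\S50]{GK} therefore applies to the sum of the $Y$'s. The sum of the $X$'s, centred and divided by $k^{2/3}$, converges in law (to $0$ if $c_f=0$). By convolution there is a continuous probability density $\varphi$ such that, uniformly for $|k-n/\lambda|\leq Rn^{2/3}$,
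$$\bP(S_{k,m}=n)=n^{-2/3}\Big(\varphi\Big(\frac{n-\lambda k}{n^{2/3}}\Big)+o(1)\Big).$$
These terms form a Riemann sum. They contribute
$$\kappa_g\Big(\frac n\lambda\Big)^\alpha\,\frac1\lambda\Big(\int_{-\lambda R}^{\lambda R}\varphi+o(1)\Big).$$

For the other $k\leq n$, put $h=|n-\lambda k|$, so that $h\geq Rk^{2/3}$. Split $S_{k,m}$ into two independent sums, each having about half of the $X$'s and half of the $Y$'s. If $S_{k,m}=n$ and $R$ is large, one of the two sums deviates from its mean by at least $h/4$.

This deviation has probability $O(kh^{-3/2})$. Indeed, some summand exceeds $h$ with probability $O(kh^{-3/2})$. Truncating the summands at $h$ shifts the mean by $O(kh^{-1/2})$, which is at most $h/8$, and leaves a variance $O(kh^{1/2})$. Chebyshev's inequality then applies. The other sum takes any prescribed value with probability $O(k^{-2/3})$, by the local limit theorem. Hence
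$$\bP(S_{k,m}=n)=O(k^{1/3}h^{-3/2}).$$
The terms with $k\geq n/(2\lambda)$ thus contribute $O(R^{-1/2}n^\alpha)$. Those with $k<n/(2\lambda)$ contribute $O(n^{-3/2}\sum_{k\leq n}k^{\alpha+1/3})$, which is $O(n^{\alpha-1/6})$ because $\alpha\geq-1$. Letting $R\to\infty$ completes the proof.
\end{proof}

As $\alpha>-5/2$, we conclude that the number of connected wide graphs with $n$ vertices is asymptotic to $\kappa_g\lambda^{-\alpha-1}n^\alpha\gamma^n$.

Let $\Pi(z)$ count unlabelled planar graphs, the empty graph included. Then $\Pi\preceq\exp\big(\sum_{q\geq1}f(z^q)/q\big)$. By~\eqref{eq:jump}, the coefficients of $\Pi$ are $O(n^{-5/2}\gamma^n)$, and in particular $\Pi(\rho)$ is finite. The same bound holds for the series $f\,\Pi$, which counts vertex-rooted planar graphs.

A wide graph is a connected wide graph together with a planar graph. In the resulting convolution, the terms where the planar graph has more than $n/2$ vertices contribute $O(n^{-5/2}\gamma^n\sum_{i\leq n}i^\alpha)=o(n^\alpha\gamma^n)$. Dominated convergence handles the rest, and gives
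\begin{equation}\label{eq:wide}
\#\{\text{wide graphs with $n$ vertices}\}\sim\Pi(\rho)\,\kappa_g\,\lambda^{-\alpha-1}\,n^\alpha\gamma^n.
\end{equation}

\begin{claim}\label{claim:narrow}
The number of narrow graphs with $n$ vertices is $O(n^{\alpha-1/2}\gamma^n)$.
\end{claim}
\begin{proof}
We use induction on $g$. Let $v_n^{(i)}$ be the number of vertex-rooted graphs with $n$ vertices that embed in $\bS_i$. For all $i<g$ we have
$$v_n^{(i)}=O(n^{5(i-1)/2}\gamma^n).$$
For $i=0$ this is the bound on $f\,\Pi$. For $i\geq1$ it follows from $v_n^{(i)}\leq n\,u_n^{(i)}$, from~\eqref{eq:wide} in genus $i$, and from the induction hypothesis.

Embed a narrow graph in $\bS_g$. Some non-contractible simple closed curve meets it in $j$ vertices and nowhere else, with $0\leq j\leq2g+2$. Cut along this curve and cap the two holes. In each cap put a new marked vertex, joined to the $j$ copies on its boundary. The original graph is determined by the new graph, the two marked vertices, and one of $j!$ bijections between their neighbourhoods.

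If the curve is non-separating, the new graph embeds in $\bS_{g-1}$ and has $n+j+2$ vertices. The number of possibilities is
$$O\big(n\,v^{(g-1)}_{n+j+2}\big)=O(n^{5(g-2)/2+1}\gamma^n).$$
If the curve is separating, we get two rooted graphs on surfaces of positive genera $g_1+g_2=g$. The number of possibilities is
$$O\Big(\sum_{n_1+n_2=n+j+2}v_{n_1}^{(g_1)}v_{n_2}^{(g_2)}\Big)=O(n^{5(g-2)/2+1}\gamma^n).$$
In both cases the exponent of $n$ equals $\alpha-1/2$.
\end{proof}

Adding the wide and the narrow graphs, we obtain:

\begin{Theorem}[asymptotic enumeration]\label{theo:enum}
For every $g\geq1$, the number of unlabelled graphs with $n$ vertices that embed in $\bS_g$ satisfies
\begin{equation}
u_n^{(g)}\sim c_g\,n^{5(g-1)/2-1}\,\gamma^n,\qquad c_g=\Pi(\rho)\,\kappa_g\,\lambda^{-5(g-1)/2}>0.
\end{equation}
The number of those that are connected is asymptotic to $u_n^{(g)}/\Pi(\rho)$.
\end{Theorem}

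The same formulas count the graphs of genus exactly $g$, since wide graphs have genus $g$ by Lemma~\ref{lem:RV}.

The proof also describes a typical graph. It is wide by Claim~\ref{claim:narrow}, and its planar components are governed by the convolution leading to~\eqref{eq:wide}. Its non-planar component is rigid by Claim~\ref{claim:rigid}, and the size of its core is located by Lemma~\ref{lem:renewal}. This gives:

\begin{Theorem}[limit laws]\label{theo:laws}
Let $g\geq1$, and let $G_n$ be uniformly random among the unlabelled graphs with $n$ vertices that embed in $\bS_g$.
\begin{itemize}
\item For every unlabelled planar graph $G$ with $i\geq0$ vertices, the probability that the planar components of $G_n$ form $G$ tends to $\rho^i/\Pi(\rho)$. In particular, $G_n$ is connected with probability tending to $1/\Pi(\rho)$.
\item With probability tending to $1$, the graph $G_n$ has genus $g$ and exactly one non-planar $3$-connected component. This component has $n/\lambda+o(n)$ vertices and $\mu n/\lambda+o(n)$ edges, and every automorphism of $G_n$ fixes it pointwise.
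\end{itemize}
The constants $\rho$, $\Pi(\rho)$, $\lambda$ and $\mu$ do not depend on $g$.
\end{Theorem}

\end{document}
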